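# Subquadratic Exact Distance Labels for Any Number of Faults

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *forbidden-set distance labeling* gives every vertex and edge of a graph $G$ a label, so that the distance from $s$ to $t$ in $G-F$ can be computed from the labels of $s$, $t$ and the elements of $F$. Copying the graph into every label costs $O(n^2)$ words. We show that subquadratic labels exist for all weighted directed graphs, with no bound on the number of failed vertices and edges. Labels of $\tilde O(n^{3/2})$ words answer each query with high probability, and labels of $\tilde O(n^{5/3})$ words answer all queries correctly. Both are built in randomized polynomial time. The scheme of Bodwin and Parter, the closest earlier work, is limited to a fixed number of edge faults in unweighted undirected graphs, and its exponent tends to 2 as that number grows. Our main tool is a family of fractional path packings for each pair of vertices. When the faults destroy many paths of a packing, their labels hold enough Reed–Solomon shares to decode the data needed for a detour. For unweighted directed graphs, we also observe that an algebraic oracle of Karczmarz and Sankowski can be split into labels of $O(n\log n)$ bits, which is optimal up to the logarithm.

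## 1 Introduction

### 1.1 Motivation and Background

A node that routes around failed or distrusted parts of a network needs distances in a graph other than the one for which its tables were built. Courcelle and Twigg [CT07], and Courcelle, Gavoille, Kanté and Twigg [CGKT07], formalized this task as *forbidden-set labeling*. Every vertex and edge of $G$ receives a label. A query consists of two vertices $s,t$ and a set $F$ of vertices and edges. The decoder sees only the labels of $s$, $t$ and the elements of $F$, and must report the distance from $s$ to $t$ in $G-F$. In this formulation $F$ is arbitrary, and the labels are fixed before its size is known.

Two simple bounds frame the problem for general $n$-vertex graphs. Labels of $O(n^2)$ words suffice, because each label can contain the graph. Labels of $\Omega(n)$ bits are necessary even without faults [GPPR04].

Bodwin and Parter [BP21] made subquadratic length the goal for exact distances. They achieved $O(n^{2-1/2^{f-1}}\log n)$ bits for a fixed number $f$ of edge faults in unweighted undirected graphs. Their method does not extend to directed or weighted graphs, and its saving disappears as $f$ grows. This leaves a basic question: do general weighted graphs have subquadratic exact labels when any number of elements may fail?

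### 1.2 Our Result

We answer this question affirmatively. Weights are integers in $\{0,\dots,W\}$, a word has $\Theta(\log(nW))$ bits, and $\tilde O(\cdot)$ hides factors polylogarithmic in $n$.

**Theorem 1.** Weighted directed $n$-vertex graphs admit two exact distance labeling schemes for arbitrary sets of vertex and edge faults.

- **(a)** The labels have $O(n^{3/2}\log^3 n)$ words. Each fixed query is answered correctly with probability at least $1-1/n$.
- **(b)** The labels have $O(n^{5/3}\log^3 n)$ words. With probability at least $1-1/n$, all queries are answered correctly. In particular, every graph has error-free labels of this size.

Both constructions run in randomized polynomial time. The decoder is deterministic, never underestimates a distance, and runs in time nearly linear in the total length of the labels it reads.

To our knowledge, these are the first subquadratic exact labels for general weighted graphs with no bound on the number of faults. They apply to undirected graphs as well. The error probability in (a) drops to $n^{-c}$ if we store $c$ independent copies and return the smallest answer. We do not know whether the exponent $3/2$ is optimal.

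The construction has two parts. The first deals with the exponential number of possible detours between two vertices. For each pair and each scale $\varphi$, we compute a *guard set* of edges and $O(\varphi\log n)$ *pivot* edges. Either more than $\varphi$ guards fail, or the detour is likely to contain a pivot. In the first case, the failed guards together hold the data for the next scale. The second part bounds the number of pairs that any edge guards. Edges that reach this bound go into a table that is shared among all labels.

Weights are the source of the difficulty. Without them, a short algebraic argument gives nearly optimal labels.

**Theorem 2.** Unweighted directed graphs admit an exact distance labeling scheme for arbitrary sets of vertex and edge faults with labels of $O(n\log n)$ bits. Each fixed query is answered correctly with probability at least $1-1/n$. Construction and decoding take polynomial time.

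The algebra behind Theorem 2 is that of Karczmarz and Sankowski [KS23]. We add only the observation that their data can be divided among the vertices. The $\Omega(n)$ lower bound also holds with this error probability: the vertex labels reveal each of the $n(n-1)$ adjacency bits with error at most $1/n$, so by Fano's inequality their total length is $\Omega(n^2)$. Table 1 compares the schemes.

**Table 1.** Exact distance labels for general graphs. The scheme of [BP21] needs only the names of the failed edges, while ours read their labels.

| Scheme | Graphs | Faults | Label size | Correct on |
|---|---|---|---|---|
| Copy the graph | weighted, directed | any | $O(n^2)$ words | all queries |
| [BP21] | unweighted, undirected | $f$ edges, $f$ fixed | $O(n^{2-1/2^{f-1}}\log n)$ bits | all queries |
| Theorem 1(a) | weighted, directed | any | $\tilde O(n^{3/2})$ words | each query w.h.p. |
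| Theorem 1(b) | weighted, directed | any | $\tilde O(n^{5/3})$ words | all queries |
| Theorem 2 | unweighted, directed | any | $O(n\log n)$ bits | each query w.h.p. |

### 1.3 Applications

Since the fault set is unrestricted, the same labels support any batch of changes to the network.

**Corollary 1.** Consider any batch of vertex deletions, edge deletions, edge insertions and weight changes that keeps all weights nonnegative. The distance from $s$ to $t$ in the updated graph can be computed, with either guarantee of Theorem 1, from the description of the batch and the labels of

- $s$ and $t$,
- the deleted or reweighted elements, and
- the endpoints of the inserted or reweighted edges.

### 1.4 Related Work

Much of the work on forbidden-set distance labels concerns restricted graph classes. These include graphs of bounded treewidth [CT07], graphs of bounded doubling dimension [ACGP16], and planar graphs [ACG12, BCGMW21]. For general undirected graphs, Dory and Parter [DP21] gave approximate labels under edge faults. Constant approximations were later obtained for edge faults by Haeupler, Long, Roeyskoe and Saranurak [HLRS26], and for vertex faults by Long [Lon26].

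The centralized version of the problem is the distance sensitivity oracle. Duan and Ren [DR22] and Dey and Gupta [DG24] gave exact oracles for multiple edge faults in weighted undirected graphs. Algebraic oracles handle many faults in directed graphs that are unweighted or have small integer weights [BS19, KS23]. An oracle may read any of its cells, whereas a labeling scheme must place the needed information at the query elements in advance.

We use several known ideas.

- Reed–Solomon code shares, a form of information dispersal [Rab89], were brought into fault-tolerant labeling by Long, Pettie and Saranurak [LPS25].
- Precomputing paths with few edges while setting congested elements aside comes from worst-case dynamic shortest paths [ACK17], especially the work of Probst Gutenberg and Wulff-Nilsen [PW20].
- Finding a point on the unknown detour and recursing on both sides is the strategy of [DR22].
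- We pack paths by multiplicative weights [GK07], round costs as in [Has92], and hit long paths with random vertices [UY91].

The new ingredient is the link between the value of a path packing and the threshold of a code. It makes the size of a share independent of the number of faults.

### 1.5 Roadmap

Section 2 fixes notation. Section 3 describes the labels and the decoder in terms of two components, and Section 4 explains how to build these components. Section 5 proves Theorem 1(a), and Section 6 proves Theorem 1(b). The remaining proofs are in Section 7. Section 8 treats unweighted graphs, and Section 9 lists open problems.

## 2 Notations and Terminologies

Let $G=(V,E)$ be a directed graph on $V=\{1,\dots,n\}$ with $m$ arcs, no loops and no parallel arcs. Let $w:E\to\{0,\dots,W\}$ be its weights. An undirected edge is treated as two arcs, and its label consists of their two labels. Paths are simple, and we often identify a path with its set of arcs. We write $d_F(u,v)$ for the distance from $u$ to $v$ in $G-F$.

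**Arc faults suffice.** Replace each vertex $v$ by an arc $e_v=(v^-,v^+)$ of weight $0$, and each arc $(a,b)$ by $(a^+,b^-)$. Give $v$ the labels of $v^-$, $v^+$ and $e_v$. A fault at $v$ becomes a fault at $e_v$, and $d_F(s,t)$ becomes the distance from $s^-$ to $t^+$. This only doubles $n$. From now on we assume $F\subseteq E$.

Adding isolated vertices, we also assume $n\ge16$. We put $\lambda=\lceil\log_2 n\rceil$, so that $\lambda\ge\ln n$ and $2\lambda+1\le n$.

**Canonical paths.** Number the arcs $e_0,\dots,e_{m-1}$ and set $w^*(e_i)=2^m w(e_i)+2^i$. A path is *lighter* than another if its total $w^*$-weight is smaller. Distinct paths have distinct $w^*$-weights, and a lighter path is never longer under $w$.

If $v$ is reachable from $u$ in $G-F$, the *canonical path* $\pi(u,v;F)$ is the lightest $u$–$v$ path in $G-F$. It has length $d_F(u,v)$, and each of its subpaths is canonical for the same $F$. The weights $w^*$ are used only during the construction and are not stored.

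**Code shares.** We use the following form of the code shares of [LPS25].

**Proposition 1.** Given a message of $z$ words and an integer $\theta\ge1$, one can assign each arc a *share* of $O(z/\theta+1)$ words so that the shares of any $\theta$ distinct arcs determine the message. Decoding takes time nearly linear in the length of these shares.

*Proof.* Let $q$ be the least prime above $n^2$. Associate the arc $(a,b)$ with the point $(a-1)n+b$ of $\mathbb F_q$. These points are distinct. Cut the message into symbols of $\lfloor\log_2q\rfloor$ bits, pad it, and read each group of $\theta$ symbols as a polynomial of degree less than $\theta$. The share of an arc lists the values of these polynomials at its point, together with $q$, $\theta$ and the message length. Fast interpolation [GG13] recovers every polynomial from $\theta$ shares. ∎

We call $\theta$ the *threshold* of the message.

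## 3 Construction Framework

Each vertex stores its distances to all other vertices in $G$, which handles $F=\emptyset$. For every power of two $f\le m$, we build separate labels for the queries with
$$f\le |F|<2f .$$
The final label is the concatenation over these at most $2\lambda$ values of $f$. The decoder chooses $f$ by counting the faults.

Fix $f$ and a *hop bound* $L$ with $1\le L\le n$. Let $\Phi=\{1,2,4,\dots,2f\}$, so that $|\Phi|\le2\lambda+1$. A *pair* is an ordered pair of distinct vertices. The labels are made from two components. The repair structure handles paths with at most $L$ arcs, and the link table joins such paths together.

### 3.1 Repair Structure

**Definition 1.** A *repair structure* consists of the following data.

- A set $\Gamma\subseteq E$ of *congested* arcs. A path is *plain* if it has between $1$ and $L$ arcs and none of them is congested.
- For some pairs $p=(u,v)$, a $u$–$v$ path $B(p)$, called the *base path*. Whenever a plain $u$–$v$ path exists, $B(p)$ must be defined and no heavier than any plain $u$–$v$ path.
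- For each pair $p$ with a base path and each $\varphi\in\Phi$, a *guard set* $X_\varphi(p)\subseteq E$ and a *pivot set* $\Pi_\varphi(p)\subseteq E$.

We also put $X_{1/2}(p)=B(p)$ and
$$X(p)=X_{1/2}(p)\cup X_1(p)\cup X_2(p)\cup\dots\cup X_f(p).$$
The *load* of an arc $e$ is the number of pairs $p$ with $e\in X(p)$.

**Definition 2.** Let $|F|<2f$, and suppose that $P=\pi(u,v;F)$ is plain. The *level* of $(u,v,F)$ is the least $\varphi\in\Phi$ with $|F\cap X_\varphi(u,v)|\le\varphi$. It exists because $2f\in\Phi$. We say that $P$ is *pierced* for $F$ if it contains an arc of $\Pi_\varphi(u,v)$, where $\varphi$ is the level.

The labels carry two kinds of *records*, each of $O(1)$ words. The *base record* of $(u,v)$ is $(u,v,w(B(u,v)))$. The *arc record* of $e=(a,b)$ is $(a,b,w(e))$. One extra bit tells the two kinds apart.

For $p=(u,v)$ and $\varphi\in\Phi$, the *repair message* $M_\varphi(p)$ contains, for every pivot $(a,b)\in\Pi_\varphi(p)$,

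- the arc record of $(a,b)$, and
- the base records of $(u,a)$ and $(b,v)$, whenever these exist.

### 3.2 Link Table

Let $H$ be the set of endpoints of congested arcs, and let $\Lambda_1,\dots,\Lambda_R\subseteq V$ be sets of *landmarks*. The *link table* contains the arc records of all congested arcs. It also contains the base record of every pair that has one and lies in $(\Lambda_j\cup H)\times(\Lambda_j\cup H)$ for some $j$.

A set $\Lambda$ *covers* a path if every $L$ consecutive vertices of the path include a vertex of $\Lambda$.

### 3.3 Labels and Decoding

The label of a vertex $v$ contains its name and all base records that start or end at $v$. The label of an arc $e$ contains:

1. the name of $e$;
2. the list of all pairs $p$ with $e\in B(p)$;
3. for every pair $p$ and every $\varphi\in\Phi$ with $e\in X_{\varphi/2}(p)$, its share of $M_\varphi(p)$ with threshold $\lceil\varphi/2\rceil$, tagged with $(p,\varphi)$;
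4. its share of the link table with threshold $f$.

Thus the pivots for scale $\varphi$ are stored at the guards for the preceding scale.

Given $(s,t,F)$, the decoder recovers the link table and every repair message for which it has enough shares. It *collects* all records in these messages and in the labels of $s$ and $t$. It then discards the arc records of arcs in $F$, and the base records of pairs listed in item 2 by some arc of $F$. Each remaining record $(u,v,\ell)$ becomes an arc from $u$ to $v$ of length $\ell$ in an auxiliary graph $D$. The output is the distance from $s$ to $t$ in $D$.

**Lemma 1.** Let $f\le|F|<2f$.

1. The output is at least $d_F(s,t)$.
2. Suppose that $P=\pi(s,t;F)$ exists, some $\Lambda_j$ covers $P$, and every plain subpath of $P$ is pierced for $F$. Then the output equals $d_F(s,t)$.
3. Suppose that all loads are at most $C$, every pivot set $\Pi_\varphi(p)$ has $O(\alpha\varphi)$ arcs, and the link table has $T$ words, where $C,\alpha\ge1$. Then vertex labels have $O(n)$ words and arc labels have $O(C\alpha\lambda+T/f)$ words.

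The decoder runs in time nearly linear in the length of its input.

The proof is in Section 7.1.

## 4 Technical Outline of Our Approach

### 4.1 Obstacles to Short Labels

Sharing the whole graph with threshold $f$ costs $O(n^2/f)$ words per label, which settles the case $f\ge\sqrt n$. For smaller $f$, random landmarks reduce the problem to paths with at most $L$ arcs. Two obstacles remain.

- A pair can have exponentially many such detours. Branching on the failed arc of each successive detour gives up to $L^{|F|}$ cases.
- One arc can lie on short paths for almost all pairs. Its label then has no room even to name those pairs.

### 4.2 First Technique: Guards and Pivots from Path Packings

Fix a pair $(u,v)$ and a set $E'\subseteq E$ of available arcs. A *candidate* is a $u$–$v$ path with at most $L$ arcs, all in $E'$.

Suppose that we greedily choose $\varphi+1$ arc-disjoint candidates, always taking the lightest one available. If $F$ destroys all of them, it has more than $\varphi$ arcs on them. Those arcs can jointly store a message $\varphi$ times larger than one share. If a chosen path survives and the canonical path is a candidate, then the canonical path must meet a chosen path. So the arcs of the chosen paths can serve as both guards and pivots.

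This simple choice gives about $\varphi L$ pivots, a factor $L$ too many for the bound $n^{3/2}$. A fractional packing removes that factor, because its dual weights tell us which arcs to sample.

**Lemma 2.** Given $(u,v)$, $E'$, $L$ and $\varphi\in\Phi$, one can compute in deterministic polynomial time

- a set $X\subseteq E'$ with $|X|\le8\varphi\lambda L$,
- a set $Y\subseteq E'$ with $|Y|\le8\varphi\lambda$, and
- a probability distribution $\mu$ on $E$,

with the following property. For every $F\subseteq E$ such that $|F\cap X|\le\varphi$ and $P=\pi(u,v;F)$ is a candidate,
$$P\cap Y\ne\emptyset\qquad\text{or}\qquad \mu(P)>\frac1{24\varphi}.$$

The lemma puts no restriction on the faults outside $X$. This is why the size of a pivot set depends on $\varphi$ and not on $|F|$.

### 4.3 Second Technique: Capping the Load

We process the pairs one at a time and withdraw an arc as soon as it guards $\lceil n^{3/2}\rceil$ pairs. Each pair uses only $O(f\lambda L)$ guards, so few arcs are withdrawn. The withdrawn arcs are the congested arcs of Definition 1.

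**Lemma 3.** Let $\alpha\ge\lambda$ be an integer bounded by a polynomial in $n$. In randomized polynomial time one can construct a repair structure such that

- all loads are at most $\lceil n^{3/2}\rceil$,
- $|\Gamma|\le17\sqrt n\,f\lambda L$, and
- $|\Pi_\varphi(p)|\le32\alpha\varphi$ for all $p$ and $\varphi$.

Only the pivot sets are random, and they have the following two properties.

1. For each fixed $(u,v,F)$ with $|F|<2f$ and $\pi(u,v;F)$ plain, this path is pierced with probability at least $1-e^{-\alpha}$.
2. With probability at least $1-n^{L+3}e^{-\alpha}$, this holds for all such $(u,v,F)$ at once.

For the landmarks we use the usual sampling bound.

**Lemma 4.** A set of $\lceil3n\lambda/L\rceil$ independent uniform vertices covers any fixed path with probability at least $1-n^{-2}$.

The choice of $L$ balances the two sources of vertices in the link table. There are $\tilde O(\sqrt n fL)$ endpoints of congested arcs and $\tilde O(n/L)$ landmarks. At $L=n^{1/4}/\sqrt f$, both numbers are $\tilde O(n^{3/4}\sqrt f)$. The table then has $\tilde O(n^{3/2}f)$ words, and sharing it with threshold $f$ cancels the dependence on $f$.

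## 5 Wrap-Up

We prove Theorem 1(a). For each power of two $f\le m$, the construction is as follows.

1. Set $L=\lceil n^{1/4}/\sqrt f\rceil$ and $\alpha=4\lambda$.
2. Build a repair structure by Lemma 3.
3. Draw one landmark set $\Lambda_1$ as in Lemma 4, and form the link table.
4. Assign the labels of Section 3.3.

**Size.** If $f\le\sqrt n$, then $n^{1/4}/\sqrt f\le L\le2n^{1/4}/\sqrt f$. Hence
$$|H|\le2|\Gamma|\le68\,n^{3/4}\sqrt f\,\lambda,\qquad |\Lambda_1|\le3n^{3/4}\sqrt f\,\lambda+1 .$$
The link table therefore has $O(|\Gamma|+(|H|+|\Lambda_1|)^2)=O(n^{3/2}f\lambda^2)$ words. If $f>\sqrt n$, it has $O(n^2)=O(n^{3/2}f)$ words.

In both cases, Lemma 1(3) bounds each label by $O(n^{3/2}\lambda^2)$ words. Summing over $f$ gives $O(n^{3/2}\lambda^3)$ words.

**Correctness.** Fix a query with $f\le|F|<2f$. If $t$ is unreachable from $s$ in $G-F$, then Lemma 1(1) forces the output $\infty$.

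Otherwise let $P=\pi(s,t;F)$. The set $\Lambda_1$ fails to cover $P$ with probability at most $n^{-2}$. The plain subpaths of $P$ do not depend on the random choices. There are at most $n^2$ of them, and each is canonical. By Lemma 3(1), each fails to be pierced with probability at most $e^{-4\lambda}\le n^{-4}$. By Lemma 1(2), the output is exact with probability at least $1-2n^{-2}\ge1-1/n$. ∎

## 6 Answering All Queries Correctly

There are exponentially many queries, so independent repetition of the whole scheme is too expensive. We amplify its two random parts separately. The pivots need to work for only $n^{O(L)}$ short paths. The landmarks are repeated $O(f)$ times, and the threshold $f$ of the link table pays for this.

*Proof of Theorem 1(b).* Use the construction of Section 5 with
$$L=\lceil n^{1/6}\rceil,\qquad \alpha=(L+7)\lambda,$$
and with $R=2f+3$ independent landmark sets.

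**Size.** Lemma 3 gives $|H|\le2|\Gamma|=O(n^{2/3}f\lambda)$, and each landmark set has $O(n^{5/6}\lambda)$ vertices. A pair in the link table either has an endpoint in $H$ or lies in some $\Lambda_j\times\Lambda_j$. The size of the table in words is therefore
$$O\Big(|\Gamma|+n|H|+\sum_{j=1}^R|\Lambda_j|^2\Big)=O(n^{5/3}f\lambda^2).$$
Also $\lceil n^{3/2}\rceil\alpha\lambda=O(n^{5/3}\lambda^2)$. By Lemma 1(3), each label has $O(n^{5/3}\lambda^2)$ words for one value of $f$, and $O(n^{5/3}\lambda^3)$ words in total.

**Correctness.** Fix $f$. By Lemma 3(2), all plain canonical paths are pierced, except with probability $n^{L+3}e^{-\alpha}\le n^{-4}$.

There are at most $n^2(m+1)^{2f}\le n^{4f+2}$ queries with $|F|<2f$. For each of them that has a canonical path, the probability that no landmark set covers this path is at most $n^{-2R}=n^{-4f-6}$. So all these paths are covered, except with probability $n^{-4}$.

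There are fewer than $n$ values of $f$. By Lemma 1, every query is answered correctly with probability at least $1-2n^{-3}\ge1-1/n$. ∎

## 7 Technical Details

### 7.1 Proof of Lemma 1

**Part 1.** Item 2 of the arc labels lets the decoder discard exactly those collected base records whose paths meet $F$. Hence every arc of $D$ represents a path in $G-F$ with the same endpoints and the same length. Distances in $D$ are therefore at least those in $G-F$.

**Part 2.** We first treat the plain subpaths of $P$.

*Claim.* Let $Q$ be a plain subpath of $P$ from $u$ to $v$, and suppose that the base record of $p=(u,v)$ is collected. Then $D$ has a walk from $u$ to $v$ of length $w(Q)$.

The base path $B(p)$ exists by Definition 1, and $Q=\pi(u,v;F)$. We use induction on the number of arcs of $Q$.

Suppose first that $B(p)$ avoids $F$. It is no heavier than $Q$, and $Q$ is the lightest $u$–$v$ path in $G-F$. Hence $B(p)=Q$. Its record is not discarded, and it gives the required arc of $D$.

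Suppose now that $B(p)$ meets $F$. Let $\varphi$ be the level of $(u,v,F)$.

- If $\varphi=1$, then $F$ contains an arc of $X_{1/2}(p)=B(p)$.
- If $\varphi\ge2$, the minimality of $\varphi$ gives $|F\cap X_{\varphi/2}(p)|>\varphi/2$.

In either case, the labels of $F$ contain at least $\lceil\varphi/2\rceil$ shares of $M_\varphi(p)$. The decoder therefore recovers this message.

Since $Q$ is pierced, it contains a pivot $e=(a,b)\in\Pi_\varphi(p)$. The arc record of $e$ is collected, and it is kept because $e\notin F$. The part of $Q$ from $u$ to $a$ is either a single vertex or a plain path with fewer arcs than $Q$. In the latter case $(u,a)$ has a base path, and its record is in $M_\varphi(p)$. Induction then gives a walk of the same length in $D$. The same holds for the part of $Q$ from $b$ to $v$. Joining these walks through $e$ proves the claim.

Now let $\Lambda_j$ cover $P$. We may assume $s\ne t$. Cut $P$ at all its vertices in $\Lambda_j\cup H$. Since $|F|\ge f$, the decoder recovers the link table. Consider one piece of $P$.

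- If the piece contains a congested arc, both endpoints of that arc lie in $H$, so the piece is that single arc. Its record is in the link table and is not discarded.
- Otherwise, the piece has at most $L-1$ interior vertices, because none of them is in $\Lambda_j$. It is therefore plain. If it starts at $s$ or ends at $t$, its base record is in a vertex label. If not, both endpoints lie in $\Lambda_j\cup H$, and its base record is in the link table. In both cases the claim applies.

Thus $D$ has a walk from $s$ to $t$ of length $w(P)=d_F(s,t)$. With Part 1, this proves Part 2.

**Part 3.** A vertex is an endpoint of at most $2(n-1)$ base records. An arc $e$ has entries in items 2 and 3 only for pairs $p$ with $e\in X(p)$, and there are at most $C$ such pairs. For each of them it stores at most $|\Phi|=O(\lambda)$ shares. The message $M_\varphi(p)$ has $O(\alpha\varphi)$ words and threshold $\lceil\varphi/2\rceil$, so each share has $O(\alpha)$ words. Item 4 takes $O(T/f+1)$ words.

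Finally, the decoder sorts the shares by their tags, interpolates, filters the records and runs Dijkstra's algorithm. Each step takes time nearly linear in the input length. ∎

### 7.2 Proof of Lemma 2

Put
$$\varepsilon=\frac1{12\varphi},\qquad N=8\varphi\lambda .$$
We construct positive arc weights $y_1,\dots,y_{N+1}$ and arc sets $Q_1,\dots,Q_N$. Start with $y_1(e)=1/m$ for all $e\in E$.

In round $j$, give each arc the integer cost $c_j(e)=\lfloor L\,y_j(e)/\varepsilon\rfloor$. Let $Q_j$ be the lightest candidate of total cost at most $L$, where "lightest" still refers to $w^*$. If there is no such candidate, let $Q_j=\emptyset$. Then set
$$y_{j+1}(e)=\frac{1}{1+2\varepsilon}\cdot\begin{cases}2y_j(e)&\text{if }e\in Q_j,\\ y_j(e)&\text{otherwise.}\end{cases}$$

We can find $Q_j$ by dynamic programming over the current vertex, the number of arcs used and the cost spent. The lightest feasible walk is a path, since deleting a cycle keeps it feasible and makes it lighter. All numbers have polynomially many bits, so the process runs in polynomial time.

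The rounding has two consequences.

**(i)** If a candidate $P$ has $y_j(P)\le\varepsilon$, then its cost is at most $L$. So $Q_j$ is a path that is no heavier than $P$.

**(ii)** Since $Q_j$ has at most $L$ arcs and cost at most $L$,
$$y_j(Q_j)\le\frac{\varepsilon}{L}\sum_{e\in Q_j}\big(c_j(e)+1\big)\le2\varepsilon .$$

By (ii) and induction, $y_j(E)\le1$ for every $j$. If an arc $e$ lies on exactly $k$ of the sets $Q_j$, then
$$\frac{2^k}{m(1+2\varepsilon)^N}=y_{N+1}(e)\le1 .$$
Using $\log_2(1+2\varepsilon)\le3\varepsilon$, we obtain
$$k\le\log_2m+3\varepsilon N\le2\lambda+2\lambda=4\lambda. \tag{1}$$

Let $X=\bigcup_jQ_j$, and let $Y$ consist of the first arc of each nonempty $Q_j$. Then $|X|\le NL$ and $|Y|\le N$, as required. Put
$$\bar y=\frac1N\sum_{j=1}^Ny_j,\qquad \mu=\frac{\bar y}{\bar y(E)}.$$
Since $\bar y(E)\le1$, we have $\mu(e)\ge\bar y(e)$ for every arc $e$.

Now suppose that $|F\cap X|\le\varphi$ and that $P=\pi(u,v;F)$ is a candidate with $P\cap Y=\emptyset$. In particular, $P$ is none of the $Q_j$. By (1), the set $F$ meets $Q_j$ for at most $4\lambda\varphi=N/2$ indices $j$.

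Consider any other index $j$. If $y_j(P)\le\varepsilon$, then by (i) the set $Q_j$ is a $u$–$v$ path in $G-F$ that is no heavier than $P$. This forces $Q_j=P$, a contradiction. Hence $y_j(P)>\varepsilon$ for at least $N/2$ indices, and
$$\mu(P)\ge\bar y(P)>\frac{\varepsilon}{2}=\frac1{24\varphi}.\qquad∎$$

### 7.3 Proof of Lemma 3

Let $C=\lceil n^{3/2}\rceil$, and start with all loads equal to zero. Process the pairs in a fixed order. When the turn of $p=(u,v)$ comes, let $E_p$ be the set of arcs whose current load is less than $C$. Candidates for $p$ are taken with respect to $E'=E_p$.

If $p$ has no candidate, it gets no base path. Otherwise we do the following.

1. Let $B(p)$ be the lightest candidate.
2. For each $\varphi\in\Phi$, apply Lemma 2 to obtain $X$, $Y$ and $\mu$. Set $X_\varphi(p)=X$. Let $\Pi_\varphi(p)$ consist of $Y$ and $24\alpha\varphi$ independent samples from $\mu$.
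3. Add one to the load of each arc in $X(p)$.

At the end, let $\Gamma$ be the set of arcs of load $C$. The samples influence nothing except the pivot sets.

Loads only increase, so $E\setminus\Gamma\subseteq E_p$ for every $p$. Hence every plain $u$–$v$ path is a candidate for $(u,v)$, and the base paths satisfy Definition 1.

Since $X(p)\subseteq E_p$, no load exceeds $C$. Moreover,
$$|X(p)|\le L+8\lambda L\,(1+2+4+\dots+f)\le17f\lambda L .$$
The sum of all loads is thus at most $17n^2f\lambda L$. It is also at least $C|\Gamma|$, which gives $|\Gamma|\le17\sqrt n\,f\lambda L$. Each pivot set has at most $8\varphi\lambda+24\alpha\varphi\le32\alpha\varphi$ arcs.

Call $(P,\varphi)$ *heavy* if $P$ is a candidate for a pair $p$ and $\mu(P)>1/(24\varphi)$, where $\mu$ is the distribution computed for $p$ and $\varphi$. For a fixed heavy $(P,\varphi)$, the samples in $\Pi_\varphi(p)$ all miss $P$ with probability at most
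$$\Big(1-\frac1{24\varphi}\Big)^{24\alpha\varphi}\le e^{-\alpha}.$$

Let $P=\pi(u,v;F)$ be plain, with $|F|<2f$, and let $\varphi$ be the level of $(u,v,F)$. The level does not depend on the samples. By Lemma 2, either $P$ meets $Y$ and is pierced, or $(P,\varphi)$ is heavy. This proves property 1.

There are at most $\sum_{k=1}^Ln^{k+1}\le n^{L+2}$ paths with between $1$ and $L$ arcs, and each path determines its pair. Also $|\Phi|\le n$. A union bound over all heavy $(P,\varphi)$ proves property 2. ∎

### 7.4 Proofs of Lemma 4 and Corollary 1

*Proof of Lemma 4.* A fixed set of $L$ vertices is missed with probability at most $(1-L/n)^{3n\lambda/L}\le e^{-3\lambda}\le n^{-3}$. A path has at most $n$ blocks of $L$ consecutive vertices. ∎

*Proof of Corollary 1.* Treat a weight change as a deletion followed by an insertion, and ignore new arcs that touch deleted vertices. Let $F$ be the set of deleted elements. Let $Z$ consist of $s$, $t$ and the endpoints of the new arcs.

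Query $d_F(u,v)$ for all $u,v\in Z$. A path in the updated graph consists of new arcs and of paths in $G-F$ with endpoints in $Z$. The answer is therefore the distance from $s$ to $t$ in the graph on $Z$ formed by the new arcs and the computed distances.

For scheme (a), use three independent copies and take the smallest answer to each query. All the at most $n^2$ queries are then correct with probability at least $1-1/n$. ∎

## 8 Unweighted Graphs

As in [KS23], we encode distances in the powers of a random adjacency matrix and use its Frobenius form. We need the standard fact that every square matrix $A$ over a field can be written as $A=UJU^{-1}$, where $J$ is block diagonal and each block is a companion matrix. Over a finite field, such $U$ and $J$ can be computed in polynomial time [Sto01].

*Proof of Theorem 2.* Split the vertices as in Section 2, but give every arc length $1$. A distance $d$ becomes $2d+1$, so it again suffices to handle arc faults.

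Let $q$ be the least prime above $n^2$. For each arc $(a,b)$, choose $A_{ab}\in\mathbb F_q$ independently and uniformly. All other entries of $A$ are zero. Write $A=UJU^{-1}$ as above. The matrix $J$ is described by its block sizes and $n$ field elements.

The label of a vertex $v$ contains its name, $q$, the description of $J$, row $v$ of $U$, and column $v$ of $U^{-1}$. The label of an arc $(a,b)$ contains $A_{ab}$ and the labels of $a$ and $b$. All labels have $O(n\log n)$ bits.

Given $(s,t,F)$, let $Z$ consist of $s$, $t$ and the endpoints of the arcs in $F$. For $u,v\in Z$ and any $k$, the labels determine
$$(A^k)_{uv}=U_{u,\cdot}\;J^k\;(U^{-1})_{\cdot,v}.$$
Work in the ring $\mathbb F_q[x]/(x^n)$, and let $M=(I-xA)^{-1}=\sum_{k<n}x^kA^k$. The decoder can compute the submatrix $M_{ZZ}$.

Let $\Delta$ agree with $A$ on the arcs of $F$ and be zero elsewhere, and let $M'=(I-x(A-\Delta))^{-1}$. Multiplying $(I-xA+x\Delta)M'=I$ on the left by $M$ gives $M'+xM\Delta M'=M$. Since $\Delta$ is supported on $Z\times Z$,
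$$M'_{ZZ}=(I+xM_{ZZ}\Delta_{ZZ})^{-1}M_{ZZ}.$$
The inverse exists because the matrix is congruent to $I$ modulo $x$. The decoder computes $M'_{st}$ and returns the least $k<n$ for which the coefficient of $x^k$ is nonzero. If there is none, it returns $\infty$.

This coefficient is the sum, over all $s$–$t$ walks of length $k$ in $G-F$, of the product of the entries of $A$ along the walk. It is zero for $k<d_F(s,t)$. For $k=d_F(s,t)<\infty$, these walks are simple paths and give distinct monomials. The coefficient is then a nonzero polynomial of degree less than $n$ in the random entries. By the Schwartz–Zippel lemma, it vanishes with probability at most $n/q<1/n$. ∎

## 9 Concluding Remarks

Every weighted directed graph has exact distance labels of subquadratic size that tolerate any set of faults. Several questions remain open.

- What is the optimal size for weighted graphs? With polynomially bounded weights, it lies between $\Omega(n)$ and $\tilde O(n^{3/2})$ bits. We know no superlinear lower bound.
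- Can error-free labels have $\tilde O(n^{3/2})$ words? For unweighted graphs, can they have $\tilde O(n)$ bits?
- Can the labels of Theorem 1(b) be built in deterministic polynomial time? Randomness is used only to choose the pivots and the landmarks.
- Can a query be answered by reading only a small part of each label?
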